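# Isoperimetric Functions of Groups and One-Tape Complexity of the Word Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(n)\ge n^2$ be superadditive. We prove that a finitely generated group whose word problem is accepted by a one-tape nondeterministic Turing machine in time $T$ embeds, with bounded distortion, into a finitely presented group with Dehn function at most $T^{1+o(1)}$. The converse holds up to a polylogarithmic factor. Thus, for $\alpha\ge2$, the finitely generated subgroups of finitely presented groups with isoperimetric function $n^{\alpha+o(1)}$ are exactly the groups with word problem in one-tape nondeterministic time $n^{\alpha+o(1)}$.

## 1. Introduction

Fix a finite presentation of a group $H$, and call a word *null* if it represents 1. The *area* of a null word is the least number of cells in a van Kampen diagram with this boundary label. The *Dehn function* $\delta_H(n)$ is the largest area of a null word of length at most $n$, and its upper bounds are the *isoperimetric functions* of $H$. We write $f\preceq g$ if $f(n)\le Cg(Cn)+Cn$ for some $C$. Up to the resulting equivalence, $\delta_H$ does not depend on the presentation.

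A function is *superadditive* if $f(m+n)\ge f(m)+f(n)$. A finitely generated subgroup has *bounded distortion* if its word length is at most a constant multiple of the ambient one. A nondeterministic machine accepts a language *in time* $T$ if it accepts exactly the words of the language, and each such word of length $n$ has an accepting computation with at most $T(n)$ steps.

Birget, Ol'shanskii, Rips and Sapir [BORS] showed that a group $G$ with word problem in multi-tape nondeterministic time $T$, where $T^4$ is superadditive, embeds with bounded distortion into a finitely presented group with isoperimetric function $n^2T(n^2)^4$. For superadditive $T^2$, Chornomaz and Wagner [CW] lowered the bound to $n^2T(n^2)^{2+\varepsilon}$ and conjectured $T^{2+\varepsilon}$. Wagner [W] reached $n^4+T^{2+\varepsilon}$ for superadditive $T$ and announced a further refinement. An analogue for semigroups is due to Birget [Bi].

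In the opposite direction, an isoperimetric function $f$ only gives an algorithm with time $f$ [SBR]. So these results leave a gap of a factor at least 2 in the exponent. The gap closes when one counts the steps of a machine with *one* tape. Our main result is the following.

**Theorem 1.1.** *Let $G$ be a finitely generated group, and let $T(n)\ge n^2$ be superadditive.*

1. *If the word problem of $G$ is accepted by a one-tape nondeterministic Turing machine in time $T$, then $G$ embeds with bounded distortion into a finitely presented group $H$ with*
$$\delta_H(n)\preceq T(n)\,2^{30\sqrt{\log T(n)}}.$$
2. *If $G$ embeds into a finitely presented group with Dehn function $\preceq T$, then its word problem is accepted by a one-tape nondeterministic Turing machine in time $\preceq T\log^4T$.*

The restriction $T\ge n^2$ is needed, since a group with subquadratic Dehn function is hyperbolic and cannot contain $\mathbb Z^2$.

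**Corollary 1.2.** *For a real $\alpha\ge2$ and a finitely generated group $G$, the following are equivalent.*

1. *$G$ embeds into a finitely presented group with Dehn function at most $n^{\alpha+o(1)}$.*
2. *There is such an embedding with bounded distortion.*
3. *$G$ is a submonoid of a finitely presented monoid with Dehn function at most $n^{\alpha+o(1)}$.*
4. *The word problem of $G$ is in one-tape nondeterministic time $n^{\alpha+o(1)}$.*

For functions that grow a little faster, nothing is lost at all.

**Corollary 1.3.** *Let $T\ge n^2$ be superadditive and satisfy $T\,2^{30\sqrt{\log T}}\preceq T$ (for example, $T$ may be equivalent to $n^{\log n}$). A finitely generated group embeds into a finitely presented group with Dehn function $\preceq T$ if and only if its word problem is in one-tape nondeterministic time $\preceq T$.*

For multi-tape machines, the relevant quantity is time multiplied by space.

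**Corollary 1.4.** *Suppose that the word problem of $G$ is accepted by a multi-tape nondeterministic machine, with a read-only input tape, simultaneously in time $t$ and work space $s\ge 1$. If $T\ge n^2+ts$ is superadditive, then $G$ embeds with bounded distortion into a finitely presented group with Dehn function $\preceq T^{1+o(1)}$.*

Taking $s=t\ge n$ proves the conjecture of [CW], with one group serving for all $\varepsilon$. When the space is small, the gain is much larger. An algorithm with logarithmic space and time $n^\alpha$, $\alpha\ge2$, now gives $n^{\alpha+o(1)}$, where that conjecture would give $n^{2\alpha+\varepsilon}$.

We do not know whether the factor $2^{O(\sqrt{\log T})}$ can be removed. In particular, we do not know whether one-tape time $O(n^2)$ always suffices for an embedding into a group with exactly quadratic Dehn function. The factor arises only in the recursion of Lemma 3.2, and all other losses are polylogarithmic. That recursion resembles Bennett's reversible simulation [Be], where a factor of the same form is unavoidable in the pebble game model [Kn].

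The proof consists of three embeddings $G\le J\le I\le H$.

- The null words of $J$ have cheap derivations by finitely many rules, similar to Smullyan's formal systems [Sm].
- In $I$ the rules become relations. Here we use small cancellation words, as in Ol'shanskii's embedding [O1], and we weight relators by squares of lengths, as in Wagner's mass conditions [W].
- The finitely presented group $H$ is built from a very simple $S$-machine. Hubs, bands and sectors come from [SBR] and [BORS]. The dyadic subdivision in Section 5 is due to Gromov [Gr]. Section 6 deals with long spokes, the difficulty for which shafts were introduced in [O2].

## 2. Preliminaries

The letter $C$ denotes constants, possibly different ones, which depend only on the finite data of the construction. In estimates, $\log t$ means $\max(1,\log_2t)$. The free group on $X$ is denoted by $F(X)$.

### 2.1. Turing Machines and Tilings

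A *two-stack machine* is a nondeterministic finite automaton with two stacks, one of which initially holds the input. It can simulate a one-tape machine with constant slowdown.

A *tile* is a unit square with coloured sides. In a tiling, adjacent tiles agree on their common side. We read the sides of a tiled rectangle from left to right and from bottom to top.

We need the theorem of Leiserson [Le] and Valiant [Va]: *a planar graph with $M$ vertices and degrees at most 4 can be laid out in a square grid of side $O(\sqrt M\log M)$, with vertices at grid points and edges along edge-disjoint grid paths, which may cross.*

**Lemma 2.1.** *Let $L\subseteq A^*$ be accepted by a two-stack machine in time $O(T(n))$, where $T(n)\ge n^2$.*

(a) *$L$ is accepted by a one-tape machine in time $O(T\log^4T)$.*

(b) *There is a finite set of tiles, whose colours include $A$ and four more letters $\vdash,\dashv,\flat,\top$, with the following property. A word $w$ lies in $L$ if and only if some tiled rectangle has bottom $\vdash w\,\flat^i\dashv$ and top $\top^j$. For $w\in L$ of length $n$, the sides of the rectangle can be taken to be $O(\sqrt{T(n)}\log^2T(n))$.*

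*Proof.* We may assume that every step pushes or pops one letter, that the first $n$ steps load the input, and that both stacks are empty at the end.

Take an accepting computation with $M=O(T(n))$ steps. Join each step to the next one, and each push to the pop that removes the same letter. The resulting graph has degrees at most 3. It is planar: put the steps on a line and use one half-plane for each stack.

Label each step by its number, by its instruction, and, for each stack, by the numbers of the pushes that created the top letter before and after the step. These labels have $O(\log M)$ bits and satisfy the following local conditions.

- Consecutive labels fit together, and the first and last labels are of the required form.
- A pop is joined to the push named in its label, removes the letter put there, and restores the top that preceded this push.

Conversely, suppose that a finite labelled graph satisfies these conditions and has exactly one vertex numbered 1. Suppose also that every other vertex has exactly one predecessor and that no vertex has two successors. Then all the vertices lie on one path, and induction along it shows that it is an accepting computation. Planarity is not needed in this direction.

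Lay the graph out in a grid of side $W=O(\sqrt M\log M)$. On each used grid edge, write the direction, kind and end labels of the graph edge running along it. The conditions above become conditions at individual grid points.

A *sweep* is one left-to-right pass of a nondeterministic finite-state transducer over a tape zone with end markers $\vdash,\dashv$. Use a zone of $O(W+n)$ blocks, each of length $O(\log M)$, and proceed as follows.

1. Spread the input into a table listing the letters with the numbers of the steps that load them. This takes $O(n\log M)$ sweeps.
2. Guess the rows of the layout one after another, keeping only the last two. All grid points of a row are checked simultaneously, bit by bit, in $O(\log M)$ sweeps.
3. Whenever a loading step is met, compare it with its entry in the table. This takes $O(\log M)$ sweeps.

The length of the zone and the number of sweeps are both $O(\sqrt T\log^2T)$. This proves (a).

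For (b), use the transitions of the transducer as tiles, with states on the vertical sides and letters on the horizontal ones. The markers force the initial and final states in every row. The accepting sweep, and no other, writes $\top$ everywhere, and no transition reads $\top$. □

**Lemma 2.2.** *For every finite monoid presentation there is a two-stack machine accepting the words equal to 1, with the following time bound. If $u$ can be transformed into the empty word by $D$ applications of relations, then $u$ is accepted in time $O(|u|+D)$.*

*Proof.* Let $\ell$ bound the lengths of the sides of the relations. Among derivations with $D$ steps, choose one for which the sequence $p_1,p_2,\dots$ of positions of the steps is lexicographically least. Then $p_{i+1}\ge p_i-\ell$, since otherwise these two steps could be interchanged. So a cursor following the derivation travels a total distance $O(|u|+D)$. Keep the two sides of the cursor in the two stacks. □

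A van Kampen diagram can be dismantled by repeatedly deleting either a pendant edge or a boundary edge together with its cell. Hence in a finitely presented group one can take $D=O(|u|+\operatorname{Area}(u))$. Lemmas 2.2 and 2.1(a) therefore prove part 2 of Theorem 1.1.

### 2.2. Small Cancellation

We use Greendlinger's lemma for free groups and for free products [LS, Chapter V, Sections 4 and 9]. It says that under the condition $C'(\lambda)$, $\lambda\le1/6$, a nontrivial element of the normal closure of the relators contains more than the fraction $1-3\lambda$ of a cyclic shift of a relator or of its inverse. In a free product, length is counted in syllables, and the condition includes $|r|>1/\lambda$. Discarding two syllables at each end gives the following form.

**Lemma 2.3.** *Assume $C'(1/100)$ over a free product. Then the normal form of a nontrivial element of the normal closure contains a block of whole syllables which forms more than $9/10$ of a cyclic shift of a relator or of its inverse. The block does not include the first or the last syllable of the element.*

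For $c\in F(X)$ put $[c]=\#_0\,c\,\#_1\,c\cdots c\,\#_{100}$, where the $\#_i$ are new letters.

**Lemma 2.4.** *Let $\mathcal D\subseteq F(X)$, and consider the group with relators $[c]$, $c\in\mathcal D$. A product $[c_1]\cdots[c_k]$ is null if and only if all $c_i$ lie in $\mathcal D$. Every null word of length $n$ is a product of conjugates of relators and their inverses, where the relators have total length at most $2n$.*

*Proof.* A subword $\#_ic\#_{i+1}$ determines the relator and the position in it. So pieces of $[c]$ have length at most $2|c|+2$, and $C'(1/20)$ holds. Each step of Dehn's algorithm then shortens the word by at least $0.7$ times the length of the relator used. This gives the second claim.

For the first, delete the factors with $c_i\in\mathcal D$. If anything remains, it is a reduced word containing no subword $(\#_ic\#_{i+1})^{\pm1}$ with $c\in\mathcal D$, so it is not null. □

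### 2.3. Patterns and Rules

A *pattern* over $\Sigma$ is a map $P:F(X)\to F(\Sigma)$, with $X$ finite, of the form
$$P(x)=c_0\,\chi_1(x)^{\pm1}c_1\cdots\chi_k(x)^{\pm1}c_k ,$$
where the $c_i$ are fixed words and the $\chi_i$ are homomorphisms. An expression in several variables $x_1,\dots,x_l$ is regarded as a pattern in one variable: let $x$ range over the free product of their domains, and let the $x_i$ be its projections. Any given values of the variables arise from some $x$ with $|x|=\sum|x_i|$.

A *rule* $P\Rightarrow Q$ is a pair of patterns in the same variable. It is *sound* in a group generated by $\Sigma$ if $Q(x)$ is null whenever $P(x)$ is.

A *norm* is a function $\nu:F(\Sigma)\to[0,\infty]$ which vanishes at 1, is subadditive, and is invariant under conjugation and inversion. Put $\mu=1000$. The norm *obeys* the rule $P\Rightarrow Q$ if
$$\nu(Q(x))\le\mu\,\nu(P(x))+(|x|+1)^2\quad\text{for all }x .$$
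The supremum of all norms obeying a given set of rules is again such a norm. We call it the *cost*.

For a finite set of patterns, the *mass* of a word is the least value of $\sum(|x_i|+1)^2$ over its factorizations into conjugates of values $P_i(x_i)^{\pm1}$ of these patterns. Mass is also a norm.

## 3. Higman Embedding

From now on $G$ and $T$ are as in part 1 of Theorem 1.1. Put
$$f(n)=T(n)\,2^{26\sqrt{\log T(n)}}.$$
The symbol $\Phi(n)$ will stand for any function of the form $Cf(Cn)$. Such functions are superadditive and at least quadratic.

### 3.1. The Group $J$

Let $A$ be a finite generating set of $G$ containing, with each $a$, a letter $a'$ that represents $a^{-1}$. Apply Lemma 2.1(b) to the language of positive null words, written in a copy $\bar A$ of $A$. Let $\Gamma$ be the set of colours.

A *frame* is a quadruple $q=(l,b,r,t)\in F(\Gamma)^4$. It is *solvable* if its entries are the left, bottom, right and top sides of a tiled rectangle. Frames can be *glued* in two ways:
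$$(l,b_1,v,t_1),\ (v,b_2,r,t_2)\ \mapsto\ (l,b_1b_2,r,t_1t_2),$$
$$(l_1,b,r_1,v),\ (l_2,v,r_2,t)\ \mapsto\ (l_1l_2,b,r_1r_2,t).$$
Gluing preserves solvability.

Put $\langle q\rangle=[l\diamond b\diamond r\diamond t]$, where $\diamond$ is a new letter. Let $J_1$ be the group with relators $\langle q\rangle$ for all solvable $q$, and let $\Sigma_1$ be its alphabet.

*Plans* are triples $(q,z,p)$ with $z,p\in F(\Sigma_1)$, defined inductively.

- For every frame $q$, the triple $(q,\langle q\rangle,\langle q\rangle)$ is a plan.
- If $(q_1,z_1,p_1)$ and $(q_2,z_2,p_2)$ are plans and $q$ is glued from $q_1$ and $q_2$, then $(q,z_1z_2,(p_1p_2)^{32})$ is a plan.

Thus $z$ lists the parts from which $q$ is glued, and $p$ is padding. There is no cancellation in these products. The total length of the entries of $q$ is at most $|z|$, and $|z|\le|p|$.

For any triple $(q,z,p)$, write the six words $l,b,r,t,z,p$ in a new copy of $\Sigma_1$, separated by another new letter. Apply $[\,\cdot\,]$ with new separators, and call the result $\langle q,z,p\rangle$. Let $J_2$ be the group with relators $\langle q,z,p\rangle$ for all plans.

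Let $J=G*J_1*J_2$, and let $\Sigma$ be the union of the three alphabets. Consider the following finite set of rules.

- **(R1)** $1\Rightarrow aa'$ for $a\in A$, and $1\Rightarrow\langle q\rangle$ for the frame $q$ of each single tile.
- **(R2)** $1\Rightarrow\langle q,\langle q\rangle,\langle q\rangle\rangle$.
- **(R3)** $\langle q_1,z_1,p_1\rangle\langle q_2,z_2,p_2\rangle\Rightarrow\langle q,z_1z_2,(p_1p_2)^{32}\rangle$, one rule for each way of gluing $q$ from $q_1$ and $q_2$.
- **(R4)** $z\,\langle q,z,p\rangle\Rightarrow\langle q\rangle$.
- **(R5)** $\langle(l,\ \vdash\bar w\,x\dashv,\ r,\ t)\rangle\Rightarrow w$, where $w\in F(A)$, $x\in F(\flat)$, $t\in F(\top)$.

All these rules are sound in $J$, by Lemma 2.4. For (R4), a null premise means that $(q,z,p)$ is a plan and that $z$ is null in $J_1$. Then all parts listed in $z$ are solvable, and hence so is $q$. For (R5), solvability forces $w$ and $x$ to be positive words, and Lemma 2.1(b) applies.

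**Lemma 3.1.** *If $(q,z,p)$ is a plan, then $\langle q,z,p\rangle$ has cost at most $|p|^2$.*

*Proof.* For initial plans, use (R2). In the inductive step put $s=|p_1|+|p_2|=|p|/32$. The variables of (R3) have total length at most $3s$. So the cost is at most $\mu s^2+(3s+1)^2\le1016s^2\le|p|^2$. □

**Lemma 3.2.** *If $q$ is solvable and its sides are at most $k$, then $\langle q\rangle$ has cost at most $Ck^2\,2^{36\sqrt{\log k}}$.*

*Proof.* Let $M(k)$ be the largest such cost. Then $M(1)\le1$.

Take a tiled rectangle with sides at most $2^ak$. By $2a$ rounds of bisection, cut it into at most $4^a$ rectangles with sides at most $k$. This yields a plan with $|p|\le C\,32^{2a}4^ak$, in which $z$ has cost at most $4^aM(k)$. By (R4) and Lemma 3.1,
$$M(2^ak)\le\mu\,4^aM(k)+C\,2^{24a}k^2 .$$
Apply this $a$ times, starting from $k=1$. We get $M(2^{a^2})\le C\mu^a2^{22a}4^{a^2}\le C\,2^{32a}4^{a^2}$. Now take $a=\lceil\sqrt{\log k}\,\rceil$. □

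**Proposition 3.3.** *Every null word of length $n$ in $J$ has cost at most $\Phi(n)$.*

*Proof.* By superadditivity it is enough to treat the three free factors. For $J_1$ and $J_2$, combine Lemma 2.4 with Lemmas 3.1 and 3.2. A null word of $G$ can be made positive at cost at most $n$, by (R1). Then apply (R5) and Lemma 3.2 with $k=O(\sqrt{T(n)}\log^2T(n))$, and note that $36/\sqrt2<26$. □

### 3.2. The Group $I$

Let $e$ be the homomorphism that sends each letter of $\Sigma$, and each letter of the variable alphabets of the rules, to a product of two new letters. All the new letters are distinct, and $E$ denotes the free group on them.

Take further letters $s_0,\dots,s_\mu$ and, for each rule $P\Rightarrow Q$ separately, letters $t_i,t_i'$ for $1\le i\le\mu$. Let $Y$ be the set of all letters introduced in this subsection. Put
$$y(z)=s_0\,e(z)\,s_1\cdots e(z)\,s_\mu\qquad(z\in F(\Sigma)),$$
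$$U_i=t_i\,e(x)\,t_i',\qquad R(x)=Q(x)^{-1}\prod_{i=1}^{\mu}U_i\,P(x)\,U_i^{-1}.$$
Define $I$ as the quotient of $J*F(Y)$ by all $z^{-1}y(z)$, and by all $R(x)$ for which $P(x)\ne1$ in $J$. By soundness, the remaining words $R(x)$ are already trivial in $J*F(Y)$.

Consider the following finitely many patterns over $\Sigma\cup Y$:

- the constants $\sigma^{-1}y(\sigma)$, for $\sigma\in\Sigma$;
- $y(z_1)\,y(z_2)\,y(z_1z_2)^{-1}$;
- for each rule, $y(Q(x))^{-1}\prod_iU_i\,y(P(x))\,U_i^{-1}$.

All their values are null in $I$, and all homomorphisms occurring in them take values in $E$. From now on, mass refers to these patterns.

**Proposition 3.4.**

(a) *$J$ embeds into $I$ with bounded distortion.*

(b) *Every null word of length $n$ in $I$ has mass at most $\Phi(n)$.*

(c) *If a word $u$ is equal in $I$ to a reduced word $z\in E$, then $|z|\le|u|$.*

(d) *If $z^{-1}uz=u'$ in $I$, where $z\in E$ and $|z|>|u|+|u'|$, then $u$ represents an element of $E$.*

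*Proof.* Regard $J*F(Y)$ as the free product of $J$ and infinite cyclic groups. In a relator $r$, every $Y$-letter is a syllable, and such letters make up at least half of the $|r|$ syllables. A run of $E$-letters has length at most $|r|/\mu$.

Each of the blocks $s_ie(z)s_{i+1}$ and $t_i^{-1}t_{i+1}e(x)t'_{i+1}$ determines the relator, its orientation and the position in it. Any block with at least $|r|/100$ syllables contains one of these, or its inverse, away from its ends. So $C'(1/100)$ holds.

Let $\|u\|$ be the number of $Y$-letters in the normal form of $u$. A *move* replaces a block forming more than $4/5$ of a cyclic shift of some $r^{\pm1}$ by the inverse of the complementary block. The replaced block has at least $3|r|/10$ letters from $Y$, so a move lowers $\|u\|$ by at least $|r|/10$.

Keep all $J$-syllables written as words over $\Sigma$. In any sequence of moves starting from a word of length $n$, the relators used have total length $O(n)$ as words over $\Sigma\cup Y$. Hence only $O(n)$ letters of $\Sigma$ are ever present or introduced. A relation of $J$ is needed only to discard a trivial syllable or to match a syllable against a relator. The letters involved then disappear, so these relations also have total length $O(n)$.

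(a) By Lemma 2.3, $J$ embeds. Suppose that a word $w$ of length $n$ equals $z\in J$ in $I$, and apply moves to $w$ as long as possible. Lemma 2.3, applied to $wz^{-1}$, shows that the final word equals $z$ in $J*F(Y)$. It has $O(n)$ letters from $\Sigma$, so $z$ has length $O(n)$ in $J$.

(b) Repeated halving of $z$, using the first two kinds of patterns, shows that $z^{-1}y(z)$ has mass $O((|z|+1)^2)$. Hence every $R(x)$ has mass $O((|x|+1)^2)$. By the form of $R(x)$,
$$\operatorname{mass}(Q(x))\le\mu\operatorname{mass}(P(x))+C(|x|+1)^2 .$$
So mass divided by $C$ obeys the rules, and on $F(\Sigma)$ mass is at most $C$ times cost. A null word of $I$ can be reduced to 1 by moves. Now (b) follows from the length estimates above and Proposition 3.3.

In (c) and (d) we may assume that $u$ and $u'$ admit no moves, and we prove the statements with $\|u\|$, $\|u'\|$ in place of the lengths.

(c) If $uz^{-1}\ne1$ in the free product, Lemma 2.3 gives a block in it. Removing a final run of $E$-letters leaves more than $4/5$ of a relator inside $u$, which is impossible. So $u=z$ in the free product.

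(d) Write $u=e_1ve_2$ and $u'=e_1'v'e_2'$, with maximal $e_i,e_i'\in E$. If $v$ or $v'$ is empty, we are done. Otherwise the word $z_1vz_2v'^{-1}$ is null, where $z_1\in E$ and $z_2=e_2ze_2'^{-1}\ne1$. As in (c), the block given by Lemma 2.3 must meet both $v$ and $v'^{-1}$. So it contains $z_2$, and
$$|z_2|\le |r|/\mu\le 3|r|/10-2|r|/\mu\le\|v\|+\|v'\| .$$
Hence $|z|\le\|u\|+\|u'\|$, a contradiction. □

### 3.3. The Group $H$

A pattern $c_0\chi_1(x)^{\pm1}\cdots c_k$ is the product of conjugates of the $\chi_j(x)^{\pm1}$ by fixed words, followed by its value at $x=1$. Let $R_0$ be the set of values of our patterns at 1.

Give the patterns disjoint variable alphabets, and let $F$ be the free group on their union. Multiply together all the products of conjugates just described, inserting trivial homomorphisms where necessary. We obtain a single expression
$$r(x)=\varphi_1(x)\,\varphi_2(x)^{-1}\varphi_3(x)\cdots\varphi_d(x)^{\pm1},\qquad x\in F,$$
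with alternating exponents and $d\ge4$. The homomorphisms $\varphi_1,\varphi_2,\varphi_3$ are trivial, and each $\varphi_j$ maps $F$ into a conjugate of $E$ in $F(\Sigma\cup Y)$. Every $r(x)$ is null in $I$. The value of any pattern at $x$ is $r(x)$ times a word from $R_0$.

Let $\Theta=F_1*\dots*F_d$, where $F_j$ is a copy of $F$. We write $x_j$ for the copy of $x$, and say that the letters of $F_j$ have *phase* $j$. A *syllable* of a word in $\Theta$ is a maximal subword of one phase.

A *sector* consists of a *domain* $D$, which is the free product of some of the $F_j$, a *tape group* $\Lambda$, and two homomorphisms $\alpha,\beta:D\to\Lambda$. Letters outside $D$ are said to *lock* the sector. We use two kinds of sectors.

- A *work sector of type* $j$, $1\le j\le d-1$, has $D=F_j*F_{j+1}$ and $\Lambda=F'*F''$, where $F'$ and $F''$ are copies of $F$. Here $\alpha(x_j)=\alpha(x_{j+1})=x'$ and $\beta(x_j)=\beta(x_{j+1})=x''$.
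- The *special sector* has $D=F_4*\dots*F_d$ and $\Lambda=I$. Here $\alpha$ is trivial and $\beta(x_j)=\varphi_j(x)$.

Write $\Theta=D*D'$. The *sector group* is $S=(D\times\Lambda)*D'$. It retracts onto $\Lambda$, and also onto $\Theta$; we denote the second retraction by $\pi$. Define $\lambda,\rho:\Theta\to S$ on letters by
$$\lambda(\theta)=\theta\,\alpha(\theta),\quad\rho(\theta)=\theta\,\beta(\theta)\quad(\theta\in D),\qquad\lambda(\theta)=\rho(\theta)=\theta\quad(\theta\in D').$$
Both maps are sections of $\pi$.

Arrange work sectors around a circle, repeating the sequence of types $1,2,\dots,d-1,d-2,\dots,2$ exactly $N$ times. Insert one special sector between some sector of type 1 and the following sector of type 2. The large number $N$ will be chosen in Section 6. Number the sectors $0,\dots,m-1$, starting with the special one. Any $2d$ consecutive sectors include all types.

Let $\mathcal K$ be the following finite 2-complex. It has vertices $o_i$, $i\in\mathbb Z/m$, loops at $o_i$ for the generators of $S_i$, and edges $k_i$ from $o_i$ to $o_{i+1}$. Its cells correspond to the following relations.

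1. In each sector, the generators of $D$ commute with the generators of $\Lambda$.
2. The words of $R_0$ are trivial at $o_0$.
3. $\rho_i(\theta)\,k_i=k_i\,\lambda_{i+1}(\theta)$ for all letters $\theta$ of $\Theta$.
4. The *hub relation* $\kappa=k_0k_1\cdots k_{m-1}=1$.

Put $H=\pi_1(\mathcal K,o_0)$. Areas of closed paths are always measured in $\mathcal K$. Contracting a maximal tree shows that these areas define the Dehn function of $H$.

For $x\in F$ put $h(x)=x_1x_2^{-1}x_3\cdots x_d^{\pm1}\in\Theta$.

**Lemma 3.5.** *A loop of length $n$ that is null in a sector group has area at most $\Phi(n)$.*

*Proof.* Let $h=h(x)$. Using $O(|x|^2)$ commutations, we get $\lambda(h)=\rho(h)$ in each work sector, and $\rho_0(h)=\lambda_0(h)\,r(x)$ in the special one. Relations 3 then give $\kappa\lambda_0(h)=\rho_0(h)\kappa$. Two hubs turn this into $r(x)=1$. Thus $r(x)$ has area $O((|x|+1)^2)$.

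By Proposition 3.4(b), the lemma holds for null words of $I$. Passing to the direct product with $D$ costs at most $n^2$ more cells. The free product with $D'$ is handled by superadditivity. □

Let $\mathcal M$ be obtained from $\mathcal K$ by deleting the hub and adding all relations of $I$ at $o_0$. By Lemma 3.5, attaching the hub to $\mathcal M$ gives back the group $H$.

The complex $\mathcal M$ represents a cycle of groups with vertex groups $S_i$ and edge groups $\Theta$. So the $S_i$ embed, and Britton's lemma holds [Se]. An equality *in* $\mathcal M$ means a homotopy of paths in $\mathcal M$. The map $\pi$ extends to all paths by killing the $k$-edges, and it respects all relations, including the hub.

For an oriented $k$-edge $e$, let $\gamma_e^-$ and $\gamma_e^+$ be the maps, each equal to $\lambda$ or $\rho$, for which $\gamma_e^-(h)\,e=e\,\gamma_e^+(h)$. A path is *reduced* if it has no subpath $eue^{-1}$ with $u$ a word in the sector group representing an element of $\gamma_e^+(\Theta)$.

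Every path of length $n$ is equal in $\mathcal M$ to a reduced path of length $O(n)$. Indeed, replace such subpaths by $\gamma_e^-(\pi(u))$ for as long as possible. The outermost replacements come from disjoint subpaths of the original path, and each has length at most $C$ times the number of $\Theta$-letters in its subpath.

## 4. Forbidden Subdiagrams

No constant in this section depends on $N$. The same is true of the constant in the preceding paragraph.

### 4.1. Computations

A *configuration* is a tuple $g=(g_1,\dots,g_{d-1})\in F^{d-1}$. It corresponds to the elements $(g_j')^{-1}g_j''$ of the tape groups of types $j$. Put $\|g\|=\sum|g_j|$.

A letter $x_j$ is *applicable* to $g$ if $g_i=1$ for all $i\ne j-1,j$. It multiplies those of $g_{j-1},g_j$ which exist by $x$ on the right. Let $Z\le\Theta$ be the subgroup generated by all $h(x)$. For $z\in Z$ we have $\lambda(z)=\rho(z)$ in every sector group, including the special one.

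**Lemma 4.1.** *Let a reduced word $h$ take the configuration $g$ to $g^*$.*

(a) *If $g$ and $g^*$ are trivial, then $h\in Z$.*

(b) *If $h$ has no letters of phase 1, then $|h|\le2d(\|g\|+\|g^*\|)$.*

(c) *If $h$ is nonempty, then $g^*$ can be taken to the trivial configuration in at most $d\|g^*\|$ steps.*

*Proof.* Write each syllable of phase 1 or $d$ as a product of two reduced words, so that the configuration between them is trivial. Then cut the computation at all trivial configurations. Inside a resulting piece, phases 1 and $d$ can occur only in the first or last syllable.

At a change of phase within a piece, the configuration is nontrivial and both letters are applicable to it. So the two phases are adjacent, and exactly one coordinate is nontrivial. An interior syllable of phase $j$ changes both $g_{j-1}$ and $g_j$. It therefore starts with one of them trivial and ends with the other one trivial. Thus the phases in a piece are monotone.

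A piece with trivial configurations at both ends must consequently run from phase 1 to phase $d$, or conversely. So it is $h(x)^{\pm1}$ for some $x$, which proves (a).

In (b) there are therefore at most two pieces. Orient a piece so that its phases increase. Each syllable except the last erases a coordinate whose length is at most the size of the initial configuration of the piece. The length of the last syllable is at most the sum of the sizes of the two end configurations. This proves (b).

In (c), the configuration $g^*$ is supported on two adjacent coordinates. Erase its highest nontrivial coordinate, say the $j$-th, by a word of phase $j$, and repeat. □

**Lemma 4.2.** *Suppose that $\lambda(h)^{-1}\rho(h)$ has length at most $s$ in a work sector of each type. Then $h=zh^*$, where $z\in Z$ and $|h^*|\le Cs$. In particular, $h\in Z$ if $s=0$.*

*Proof.* Fix a type, and consider the maximal subwords of $h$ that lie in its domain. Suppose that $v$ is the first of them with $\alpha(v)\ne1$, and write $h=h'vh''$. Then
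$$\lambda(h)^{-1}\rho(h)=\lambda(h'')^{-1}\,\alpha(v)^{-1}\beta(v)\,\rho(h''),$$
and there is no cancellation in the free product. So $|h''|\le s$ and $|\alpha(v)|\le s$.

It follows that, after its last $s$ letters are deleted, $h$ is applicable to the trivial configuration and leads to a configuration of size at most $2ds$. Now use parts (c) and (a) of Lemma 4.1. □

### 4.2. Hubs

Consider a path $v=e_1w_1e_2\cdots w_{R-1}e_R$, where $e_1\cdots e_R=k_ik_{i+1}\cdots$ and the $w_l$ are arbitrary closed paths. We say that $v$, and also $v^{-1}$, *follows a hub* along these $R$ edges if there are $h_1,\dots,h_R\in\Theta$ such that
$$w_l=\lambda(h_l)^{-1}\rho(h_{l+1})\quad\text{in }\mathcal M\qquad(1\le l<R).$$
In this case
$$v=\rho(h_1)^{-1}\,e_1\cdots e_R\,\lambda(h_R)\quad\text{in }\mathcal M.\tag{1}$$
All the $h_l$ may be multiplied on the left by the same element of $Z$.

**Lemma 4.3.** *Let $v$ follow a hub along $R>2d$ edges.*

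(a) *The sequence $(h_l)$ is unique up to such a multiplication.*

(b) *If $v^*=e_lw_l\cdots e_{l+2d}$, then the sequence can be chosen with $|h_l|\le C|v^*|$.*

*Proof.* We have $h_i^{-1}h_{i+1}=\pi(w_i)$. So two sequences differ by a common left factor $z$. This factor satisfies $\lambda(z)=\rho(z)$ in sectors of all types, and (a) follows from Lemma 4.2.

For $l\le i<l+2d$, the path $w_i$ equals a word of length $O(|w_i|)$ in its sector group. In this group,
$$\lambda(h_l)^{-1}\rho(h_l)=\lambda(h_l^{-1}h_i)\,w_i\,\rho(h_{i+1}^{-1}h_l)$$
has length $O(|v^*|)$. Lemma 4.2 now gives (b). □

Consider a van Kampen diagram over $\mathcal M$ and the hub, with the least possible number of hubs for its boundary label. The cells of relations 3 form bands, and a band that starts on a hub is a *spoke*. Each $k_i$ occurs only once in the hub, so a spoke ends on another hub or on the boundary.

Two spokes adjacent at a hub are *parallel* if they end on the same hub, or both on the boundary, and the disc between them contains neither a hub nor the base point. Chains of parallel spokes form *bundles*.

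**Lemma 4.4.** *A bundle joining two hubs has at most $2d$ spokes.*

*Proof.* Each spoke has sides $\rho(h)$ and $\lambda(h)$ for some $h\in\Theta$. The disc between two parallel spokes gives an equality $\lambda(h)=\rho(h')$ in a sector group, and applying $\pi$ shows that $h=h'$.

If there were $2d+1$ spokes, Lemma 4.2 would give $h\in Z$. Then $\rho(h)$ would commute in $\mathcal M$ with the corresponding cyclic shift of $\kappa$. The subdiagram formed by the two hubs and one spoke could be replaced by a diagram without hubs, contrary to minimality. □

**Lemma 4.5.** *A closed path that is null in $H$ but not in $\mathcal M$ has a subpath following a hub along $m-24d$ edges.*

*Proof.* Take a diagram as above. Consider the regions which are cut off by two spokes going from one hub $\Pi_0$ to the boundary, and which contain a hub but contain neither $\Pi_0$ nor the base point. Let $\Omega$ be a minimal such region. If there is none, let $\Omega$ be the whole diagram. By minimality, the spokes from any hub of $\Omega$ to the boundary form at most one bundle.

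Let $\Omega$ contain $n_0\ge1$ hubs. Form the plane graph whose vertices are these hubs, together with $\Pi_0$ if it is defined, and whose edges are the bundles in $\Omega$ joining them. This graph has no loops and no bounded face that is a 2-gon. By Euler's formula it has at most $3(n_0+1)\le6n_0$ edges.

Hence some hub of $\Omega$ has at most 12 bundles going to other hubs. By Lemma 4.4, at least $m-24d$ of its spokes go to the boundary, and they form one bundle. The discs between consecutive spokes of this bundle give the required equalities. □

In particular, every sector group embeds into the fundamental group of $\mathcal K$.

## 5. Estimating Areas of Paths That Are Null in $\mathcal M$

A *ladder* with $R$ edges consists of two reduced paths
$$U=e_1u_1e_2\cdots e_R,\qquad V=e_1v_1e_2\cdots e_R$$
and reduced words $h_1,\dots,h_R\in\Theta$, called *rungs*. Here the $e_i$ are $k$-edges or their inverses, and $u_i,v_i$ are words in sector groups satisfying
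$$u_i\,\gamma^-_{e_{i+1}}(h_{i+1})=\gamma^+_{e_i}(h_i)\,v_i.\tag{2}$$
The *width* of the ladder is $\sigma=|U|+|V|$. Its *area* is the area of the loop $U\gamma^+_{e_R}(h_R)V^{-1}\gamma^-_{e_1}(h_1)^{-1}$.

The lengths of the rungs differ by at most $\sigma$. By Lemma 3.5, a ladder with a bounded number of edges has area at most $\Phi(\sigma+|h_1|)$. We shall remove the restriction on the number of edges.

The $i$-th sector of a ladder is a *turn* if $e_{i+1}=e_i^{-1}$, and it is *crossed* otherwise. We write $h[t]$ for the prefix of length $t$ of a reduced word $h$.

**Lemma 5.1.** *In a sector group, let $y\in\ker\pi$, let $\gamma,\gamma'\in\{\lambda,\rho\}$, and put $y(t)=\gamma(h[t])^{-1}y\,\gamma'(h[t])$. Suppose that $y(0)$ and $y(|h|)$ have length at most $s$. Then $y(t)\in\Lambda$ for $s\le t\le|h|-s$. If $t$ and $t+1$ both lie in this range and the $(t+1)$-st letter of $h$ locks the sector, then $y(t)=y(t+1)=1$.*

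*Proof.* The kernel of $\pi$ is the free product of the groups $g\Lambda g^{-1}$, indexed by the cosets $gD\subseteq\Theta$. These cosets are subtrees of the Cayley tree of $\Theta$.

Put $\hat y(t)=h[t]\,y(t)\,h[t]^{-1}$. A locking letter does not change $\hat y(t)$. Any other letter multiplies it on both sides by elements of the factor indexed by $h[t]D$.

Therefore a coset occurring in the normal form of $\hat y(t)$ meets the union of the $s$-ball about 1 and the geodesic $[1,h[t]]$. Arguing from the other end, it also meets the union of the $s$-ball about $h$ and the geodesic $[h[t],h]$. So it contains $h[t]$, which proves the first claim. A locking letter changes the coset but not the element, which proves the second. □

**Lemma 5.2.** *There is a constant $C_0$ with the following property. Consider a ladder with at most $4d+1$ edges and with $|h_1|>C_0\sigma$.*

(a) *If it crosses work sectors of all types, then $U$ follows a hub.*

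(b) *If it does not, and it has exactly $4d+1$ edges, then its area is at most $C\sigma|h_1|+\Phi(\sigma)$.*

*Proof.* By (2), $h_i=p_ih_1q_i$ with $|p_i|,|q_i|\le\sigma$. Put
$$y_i=\gamma^+_{e_i}(p_i)^{-1}\,u_i\,\gamma^-_{e_{i+1}}(p_{i+1}),$$
where $p_1=1$ and $p_{i+1}=\pi(u_i)^{-1}p_i$. Then $y_i\in\ker\pi$, and Lemma 5.1 applies to $y_i$ and $h_1$ with $s=O(\sigma)$.

Delete $O(\sigma)$ letters from each end of $h_1$, and call the remaining word $h$. At each time $t$ along $h$, the $i$-th sector now has a *content* $y_i(t)$ in its tape group. The contents have the following properties.

- The initial and final contents have length $O(\sigma)$.
- The content is trivial before and after a letter that locks the sector.
- The content of a turn is never trivial, because $U$ is reduced. So no letter of $h$ locks a turn.

The parts of the relations (2) outside the range of $h$ have length $O(\sigma)$ and area at most $\Phi(\sigma)$. We need two observations.

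(i) *If $h$ has a single phase, and this phase lies in the domain of a crossed work sector, then $|h|=O(\sigma)$.* Indeed, project the content to $F'$. It is multiplied on one side by a reduced copy of $h^{\pm1}$.

(ii) *If $h$ has exactly the two phases $j$ and $j+1$, and a sector of type $j\pm1$ is crossed, then $h$ has a single phase apart from $O(\sigma)$ letters at its ends.* Indeed, one of the two phases locks that sector. By the projection used in (i), a syllable of the other phase cannot lie between two locking letters. If it lies at an end of $h$, its length is $O(\sigma)$.

*Proof of* (a). If $C_0$ is large, then (i) and (ii) show that $h$ does not lie in the domain of any work sector. So every work sector is locked at some time. Hence none of them is a turn, and all work sectors of a given type have the same contents, up to inversion. These contents form a computation in the sense of Section 4.1.

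By Lemma 4.1(b), $h$ contains a letter of phase 1. This letter locks the special sector too, so there are no turns at all. At the time of this letter, only the sectors of type 1 can have nontrivial contents, and one word of phase 1 makes all of them trivial. This means that $U$ follows a hub.

*Proof of* (b). Among any $2d$ consecutive sectors of the ladder there is a turn. So there are two consecutive turns, at different places on the circle. At least one of them is a work sector, say of type $j$. Then $h\in F_j*F_{j+1}$.

Suppose that both phases occur in $h$, and move from this turn towards the other one. The next sector has type $j\pm1$ or is special. In the latter case $j\le2$, so the special sector is locked and hence crossed, and the sector after it has type $j\pm1$. A sector of type $j\pm1$ is locked by some letter of $h$, so it is crossed. By (ii), after a further trimming we may assume that $h$ has a single phase.

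By (i), every work sector is now either locked throughout or a turn. In a work turn, the content is a nontrivial element $y$ of a free group, conjugated by the prefixes of a reduced copy $g$ of $h$. The displacement function of $y$ on the Cayley tree is convex. So all the contents have length $O(\sigma)$.

Moreover, both 1 and $g$ lie within distance $O(\sigma)$ of the axis of $y$. The geodesic $[1,g]$ runs along this axis apart from its ends. Consequently
$$h=p\,v^kq,\qquad |p|,|v|,|q|=O(\sigma).\tag{3}$$

Next consider a special sector that is not locked. Let $z_t$ be the image of $h[t]$ under $\beta$, computed in the free group $F(\Sigma\cup Y)$, and put $z=z_{|h|}$. In a free group, the elements $w^i$, $0\le i\le k$, lie within distance $|w|$ of the geodesic $[1,w^k]$. So by (3) all the $z_t$ lie within $O(\sigma)$ of $[1,z]$.

The content at time $t$ is $y$, $yz_t$, $z_t^{-1}y$ or $z_t^{-1}yz_t$, according to the directions of the two edges. In the first case, and also whenever $|z|=O(\sigma)$, these words freely reduce to length $O(\sigma)$.

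Otherwise, recall that $z$ lies in a fixed conjugate $E^*$ of $E$. Proposition 3.4(c) excludes the second and third cases, because the final content is short. In the fourth case, Proposition 3.4(d) and (c) allow us to replace $y$ by a word of length $O(\sigma)$ lying in $E^*$. By (c) again, $z^{-1}yz$ then freely reduces to length $O(\sigma)$. By convexity, so do all the words $z_t^{-1}yz_t$.

Thus in every sector the contents are represented by words of length $O(\sigma)$, and consecutive words are related by free reductions and $O(\sigma)$ commutations. In addition we need at most two relations of length $O(\sigma)$ in $I$, at the ends. The bands along the rungs have $O(|h_1|)$ cells. This proves (b). □

**Lemma 5.3.** *If $U$ follows a hub along all its $k$-edges, then the ladder has area at most $\Phi(\sigma+|h_1|)$.*

*Proof.* By (2), $V$ follows a hub as well. After cutting off a subladder with fewer than $m$ edges and one sector, we may assume that $m$ divides $R$.

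Divide $U$ into subpaths $U_j$ with $m$ edges $e_i$ each. By (1) and Lemma 4.3(b), $U_j$ is equal in $\mathcal M$ to $\rho(g)^{-1}\kappa'\lambda(g')$, or to the inverse of such a path. Here $\kappa'$ is a cyclic shift of $\kappa$ and $|g|,|g'|=O(|U_j|)$. This equality is a ladder with $m$ edges, so its area is at most $\Phi(|U_j|)$. One hub then removes $\kappa'$.

Treat $V$ in the same way. What remains is a loop of length $O(\sigma+|h_1|)$ without $k$-edges. It is null in $H$, hence in its sector group, and Lemma 3.5 applies. □

**Lemma 5.4.** *Every ladder has area at most $\Phi(n)$, where $n=\sigma+|h_1|$.*

*Proof.* Cut the ladder into subladders, each beginning with the last edge of the previous one. If the upper side of the next $4d+1$ edges follows a hub, take the longest subladder starting there with this property, and call it a *run*. Otherwise take these $4d+1$ edges, or all the remaining edges if there are fewer.

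Let $\sigma_1,\sigma_2,\dots$ be the widths of the subladders. Then $\sum\sigma_i\le2\sigma$, and all rungs have length at most $n$. The last subladder has area at most $\Phi(n)$.

Any other subladder that is not a run has area at most $C\sigma_in+\Phi(\sigma_i)$. This follows from Lemma 5.2 if its first rung is longer than $C_0\sigma_i$, and from Lemma 3.5 otherwise.

Now consider a run that is not last. Its final $2d+1$ edges, together with the next edge, form a ladder that crosses all types. By maximality and Lemma 4.3(a), the upper side of this ladder does not follow a hub. So Lemma 5.2(a) bounds its rungs, and hence all rungs of the run, by $C(\sigma_i+\sigma_{i+1})$. By Lemma 5.3, the run has area at most $\Phi(\sigma_i+\sigma_{i+1})$.

The bands needed to join the subladders have at most $n^2$ cells in all. Summing these bounds proves the lemma. □

**Proposition 5.5.** *A closed path of length $n$ that is null in $\mathcal M$ has area at most $\Phi(n)\log n$.*

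*Proof.* First consider a null triangle of perimeter $s$ with reduced sides. In the Bass–Serre tree of $\mathcal M$, its sides project to geodesics forming a tripod. The two sides over each leg bound a ladder. The rungs are $\pi$-images of parts of the triangle, so they have length at most $s$. Removing the three ladders leaves at most four null loops of length $O(s)$ in sector groups. So the triangle has area at most $\Phi(s)$.

Now halve the given path repeatedly, down to single edges. For each subpath obtained, choose a reduced path equal to it in $\mathcal M$ and of at most proportional length. A subpath and its two halves give a triangle as above. By superadditivity, each of the $O(\log n)$ levels contributes at most $\Phi(n)$. The reduced path chosen for the whole loop has no $k$-edges, and Lemma 3.5 applies to it. □

## 6. Estimating the Isoperimetric Function of $H$

Put $c=24d$. Let a subpath $v$ follow a hub along $R=m-c$ edges; we describe the forward direction, the other one being symmetric. Let $K$ be the path of $c$ edges such that $e_1\cdots e_RK$ is a cyclic shift of $\kappa$. A *hub move* replaces $v$ by
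$$\rho(h_1)^{-1}K^{-1}\lambda(h_R).$$

By (1), the same result is obtained, up to equality in $\mathcal M$, by inserting the loop $\rho(h_l)^{-1}\kappa_l^{-1}\rho(h_l)$ just before $e_l$. Here $\kappa_l$ is the cyclic shift of $\kappa$ that begins with $e_l$. We call this the *loop of the move*. It has area at most 1, and it contains $K^{-1}$. We are free to choose $l$, and to change the sequence $(h_i)$ by an element of $Z$.

A hub move need not shorten the path, because $h_1^{-1}h_R$ may be a long element of $Z$. The next lemma controls the lengths nevertheless.

**Lemma 6.1.** *If $N$ is large enough, then every path $w$ of length $n$ can be transformed by hub moves into a path admitting none, in such a way that:*

1. *all the intermediate paths, and all the loops of the moves, have length $O(n)$;*
2. *the total length of the loops is $O(n\log n)$.*

*Proof.* If $m>2c$, each move lowers the number of $k$-edges, so the process terminates.

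The *height* of a vertex of a path is the $\pi$-image of the initial segment ending there. Let $g_0,\dots,g_n\in\Theta$ be the heights along $w$. Then $\operatorname{dist}(g_a,g_b)\le|a-b|$.

We keep the current path divided by *marks* into pieces. Each piece is either a single edge or a word $\lambda(h)$ or $\rho(h)$ with $h$ reduced. Each mark has an *anchor* in $\{0,\dots,n\}$, and the anchors do not decrease along the path. Initially all vertices of $w$ are marks, and each is anchored at its own number. We maintain two conditions.

- **(M1)** At most $c+1$ marks have the same anchor.
- **(M2)** If $a^-<a<a^+$ are consecutive anchors, then the height of a mark with anchor $a$ is within $a^+-a^-$ of $g_a$. The two ends of the path are the only marks with anchors $0$ and $n$.

The length of a piece is at most $C(1+\delta)$, where $\delta$ is the distance between the heights of its ends. Summing over the pieces shows that the whole path has length $O(n)$.

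Similarly, consider a subpath between marks whose anchors lie strictly between two anchors $a'<a''$. It has length at most $C(a''-a')$, and the heights of its marks are within $2(a''-a')$ of both $g_{a'}$ and $g_{a''}$. These constants do not depend on $N$.

Suppose that a move is possible on $v$, and let $b_0\le b_1$ be the anchors of the ends of $v$. Let $r\ge4$ be an integer, to be chosen independently of $N$. For large $N$, we can find $r$ subpaths $e_lw_l\cdots e_{l+2d}$ of $v$, separated from each other and from the ends of $v$ by at least $3(c+1)$ of the edges $e_i$.

For each of these subpaths, let $a'$ and $a''$ be the nearest anchors below and above all of its own anchors. By (M1), the $r$ intervals $[a',a'']$ have disjoint interiors and lie strictly between $b_0$ and $b_1$. Choose a subpath for which
$$\varepsilon=a''-a'\le(b_1-b_0)/r .$$
Its length is $O(\varepsilon)$. By Lemma 4.3(b) we can arrange that $|h_l|\le C_1\varepsilon$, where $C_1$ does not depend on $N$ or $r$. Fix $r\ge C_1+2$, and then fix $N$.

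Perform the move with this $l$. Its loop has length $O(\varepsilon)$. Delete the interior marks of $v$, and mark the $c+1$ vertices of $K^{-1}$. They all have the same height, which is at distance $|h_l|$ from the height of the start of $e_l$. So this height is within $(C_1+2)\varepsilon\le b_1-b_0$ of both $g_{a'}$ and $g_{a''}$.

Give all the new marks the anchor $a''$ if $a''-b_0\ge(b_1-b_0)/2$, and the anchor $a'$ otherwise. The neighbours of this anchor are now $b_0$ and $b_1$, and no new anchors have been created. Hence (M1) and (M2) persist.

Finally, charge the length of the loop to the $\varepsilon$ unit segments of $[a',a'']$, at $O(1)$ each. Before the move, each of these segments lay in a gap of length at most $\varepsilon$ between consecutive anchors. After the move it lies in a gap of length at least $(b_1-b_0)/2\ge2\varepsilon$. Gaps never shrink, so each unit segment is charged at most $\log n$ times. □

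**Proposition 6.2.** $\delta_H(n)\le\Phi(n)\log^2n$.

*Proof.* Apply Lemma 6.1 to a null closed path of length $n$. By Lemma 4.5, the final path is null in $\mathcal M$. Group the moves into $O(\log n)$ consecutive rounds, so that the loops of each round have total length $O(n)$.

Let a round take $w'$ to $w''$. Starting from $w'$, insert the loops of this round one after another, without simplifying anything. This is possible for the following reason. By induction, the $k$-edges of the current path correspond, in order, to some of the $k$-edges of the unsimplified path, and the corresponding initial segments are equal in $\mathcal M$.

Using $O(n)$ hubs, we thus obtain a path of length $O(n)$ that is equal to $w''$ in $\mathcal M$. By Proposition 5.5, the loop $w'w''^{-1}$ has area at most $\Phi(n)\log n$. Summing over the rounds, and applying Proposition 5.5 to the final path, completes the proof. □

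Since $T(n)\ge n^2$, we have $\Phi(n)\log^2n\preceq T(n)\,2^{30\sqrt{\log T(n)}}$.

## 7. Length Distortion

**Lemma 7.1.** *The group $I$ embeds into $H$ with bounded distortion.*

*Proof.* Injectivity was noted after Lemma 4.5. Let a closed path $w$ of length $n$ at $o_0$ be equal in $H$ to a word $u$ in the generators of $I$. By Lemma 6.1, $w$ is equal in $H$ to a path $w^*$ of length $O(n)$ that admits no hub move.

The word $u$ has no $k$-edges, so $w^*u^{-1}$ admits no hub move either. By Lemma 4.5, $w^*=u$ in $\mathcal M$. A reduced form of $w^*$ is then a word of length $O(n)$ in the generators of $S_0$. Applying the retraction $S_0\to I$ gives a word of length $O(n)$ equal to $u$ in $I$. □

The group $G$ is a free factor of $J$. So Proposition 3.4(a) and Lemma 7.1 show that $G$ has bounded distortion in $H$. Together with Proposition 6.2, this completes the proof of Theorem 1.1.

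*Proof of the corollaries.* If $t(n)\le n^{\alpha+o(1)}$, then $n^2+n\max_{k\le n}t(k)/k$ is a superadditive upper bound for $t$ that is again at most $n^{\alpha+o(1)}$. So Theorem 1.1 gives $4\Rightarrow2$ in Corollary 1.2. The implication $2\Rightarrow1$ is trivial. The remark after Lemma 2.2 gives $1\Rightarrow3$, and Lemmas 2.2 and 2.1(a) give $3\Rightarrow4$.

Corollary 1.3 follows from the two parts of Theorem 1.1.

For Corollary 1.4, keep the contents of all work tapes on additional tracks of the input tape, next to the input head, and shift them whenever this head moves. A one-tape machine then simulates each step in time $O(s)$, and Theorem 1.1 applies. □
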